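\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\oP}{o_{\P}}
\newcommand{\Eenv}{\E^{\mathrm{env}}}
\newcommand{\Penv}{\P^{\mathrm{env}}}

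\title[The smallest gap between divisors]{On the smallest gap between the divisors of a random integer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the quantity
\[
E(n):=\min\{\log(d'/d):\ d\mid n,\ d'\mid n,\ d<d'\}
\]
from Erd\H{o}s's problem on the propinquity of divisors. For almost all $n$ it was known up to a bounded power of $\log\log n$. We find its exact order and its limit law: $3^{\omega(n)}E(n)/\log n$ has a limiting distribution, which is an explicit mixture of exponential laws. More generally, the rescaled logarithms of the smallest ratios of divisors converge to a Poisson process with a random rate. The rate is the density at the origin of a randomly signed Poisson--Dirichlet sum. It has a power tail, whose exponent $\kappa\approx0.174$ solves $3^{-\kappa}=1-\kappa$. In the proof we condition on the rounded logarithms of the prime factors. These determine the rate, while the rounding errors produce the Poisson statistics.
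\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $1=d_1<\dots<d_{\tau(n)}=n$ be the divisors of an integer $n\ge2$, and consider the gaps $\log(d_{i+1}/d_i)$. Tenenbaum \cite{Te79} proved that the largest gap, divided by $\log n$, has a limiting distribution. Erd\H{o}s and Tenenbaum \cite{ET} obtained limit laws for the statistics of a typical gap. This paper gives the limit law for the smallest gap,
\[
E(n):=\min_{1\le i<\tau(n)}\log(d_{i+1}/d_i).
\]

\subsubsection{The propinquity of divisors}

Erd\H{o}s \cite{Er48} conjectured that $E(n)<\log2$ for almost all $n$, and later that
\begin{equation}\label{erdos}
E(n)=(\log n)^{1-\log3+o(1)}
\end{equation}
for almost all $n$. The lower bound in \eqref{erdos} is due to Erd\H{o}s and Hall \cite{EH}. The upper bound, and with it the original conjecture, is the theorem of Maier and Tenenbaum \cite{MT}. The history is told in \cite{HT,Te13}.

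The sharpest estimate we know of is that of Raouj, Stef and Tenenbaum \cite{RST}. With $\omega(n)$ the number of distinct prime factors of $n$, they showed that for almost all $n$,
\begin{equation}\label{RST}
E(n)=\frac{\log n}{3^{\omega(n)}}\,(\log\log n)^{O(1)}.
\end{equation}
Thus $\omega(n)$ accounts for the Gaussian fluctuations of $\log E(n)$. The estimate \eqref{RST} does not decide whether a correction by a power of $\log\log n$ is really present, nor whether $E(n)$ has a limit law after the right normalization. We answer both questions.

\subsubsection{Ratios of divisors as signed sums}

The number $E(n)$ is the least positive element of the symmetric set
\[
\cR(n):=\{\log(d'/d):\ d,d'\mid n\}=\Big\{\sum_{p^\nu\|n}e_p\log p:\ e_p\in\Z,\ |e_p|\le\nu\Big\},
\]
which has $T(n):=\tau(n^2)$ elements. Let $\mu_n$ be the uniform probability measure on $\cR(n)$, and put
\[
N(n,h):=\#\big(\cR(n)\cap(0,h]\big),\qquad G(n):=T(n)/3^{\omega(n)}.
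\]

Throughout, $\bn$ is a uniformly random integer in $[1,x]$, and $x\to\infty$. Let $(\nu_p)$ be independent with $\P(\nu_p\ge k)=p^{-k}$ for integers $k\ge0$. Then $G(\bn)$ converges in law to
\[
G:=\prod_{p:\,\nu_p\ge1}\frac{2\nu_p+1}{3},\qquad\text{and}\qquad \E G=\prod_p\big(1+O(p^{-2})\big)<\infty .
\]

The overall shape of $\mu_{\bn}$ is dictated by the large prime factors. Let $U_1,U_2,\dots$ be independent and uniform in $(0,1)$, and set $W_j:=U_1\cdots U_{j-1}(1-U_j)$. The decreasing rearrangement of $W=(W_j)_{j\ge1}$ has the Poisson--Dirichlet law with parameter $1$. By Billingsley's theorem \cite{Bi}, it is the limit in finite-dimensional distributions of $(\log P_j/\log x)_{j\ge1}$, where $P_1\ge P_2\ge\cdots$ are the prime factors of $\bn$. Let $\mu_W$ be the conditional law, given $W$, of
\[
\sum_{j\ge1}\epsilon_jW_j,\qquad \epsilon_j\ \text{independent and uniform in }\{-1,0,1\}.
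\]
The key quantity is the density of $\mu_W$ at the origin,
\begin{equation}\label{def:rho}
\rho:=\lim_{\eta\downarrow0}\frac{\mu_W([-\eta,\eta])}{2\eta}.
\end{equation}
We take $W$ to be independent of $G$.

\subsection{Main result}

Let $\kappa\approx0.174$ be the unique root in $(0,1)$ of $3^{-\kappa}=1-\kappa$.

\begin{prop}\label{prop:rho}
The limit \eqref{def:rho} exists in probability, and $0<\rho<\infty$ almost surely. There is a constant $c_0>0$ such that $\P(\rho>t)\sim c_0t^{-\kappa}$ as $t\to\infty$.
\end{prop}

Define the rescaled set of ratios
\[
\Pi_n:=\Big\{\frac{T(n)}{\log n}\,r:\ r\in\cR(n),\ r>0\Big\}.
\]

\begin{theorem}\label{thm:main}
As $x\to\infty$,
\[
\Big(\frac{N(\bn,1)\log\bn}{T(\bn)},\ G(\bn),\ \Pi_{\bn}\Big)\ \Longrightarrow\ (\rho,G,\Pi),
\]
where, given $\rho$ and $G$, the process $\Pi$ is Poisson on $(0,\infty)$ with constant rate $\rho$.
\end{theorem}

For the third component, convergence refers to the numbers of points in any finite list of bounded subintervals of $(0,\infty)$. Taking the first point gives the law of the smallest gap.

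\begin{cor}\label{cor:main}
For every $t>0$, the integers $n$ with
\[
E(n)\le t\,\frac{\log n}{3^{\omega(n)}}
\]
have natural density $F(t):=1-\E e^{-t\rho G}$. The function $F$ is continuous and strictly increasing, with $F(0+)=0$ and $F(\infty)=1$. Moreover $F(t)\sim c_1t^\kappa$ as $t\downarrow0$, where $c_1=c_0\,\Gamma(1-\kappa)\,\E G^\kappa$.
\end{cor}

In particular, for any $\xi(n)\to\infty$, almost all $n$ satisfy
\[
\frac1{\xi(n)}\cdot\frac{\log n}{3^{\omega(n)}}\le E(n)\le\xi(n)\cdot\frac{\log n}{3^{\omega(n)}},
\]
and each inequality fails on a set of positive density if $\xi$ is constant. So there is no $\log\log n$ correction in \eqref{RST}.

The same random rate governs every scale between that of $E(n)$ and that of $\log n$.

\begin{theorem}\label{thm:scales}
Let $h=h(x)>0$ satisfy $h=o(\log x)$, and suppose that $hT(\bn)/\log x\to\infty$ in probability. Then
\[
\frac{N(\bn,h)}{h\,N(\bn,1)}\longrightarrow1\qquad\text{in probability}.
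\]
\end{theorem}

For $h=\log2$, the two theorems give an asymptotic form of the Maier--Tenenbaum theorem. The number of ratios of divisors of $\bn$ lying in $(1,2]$, divided by $3^{\omega(\bn)}/\log\bn$, converges in law to $\rho G\log2$.

\subsection{A conjecture for atypical integers}

Our estimates converge because $\log3>1$. For integers with about $\theta\log\log x$ prime factors the corresponding condition is $\theta\log3>1$. We expect the following, which we do not prove.

\begin{conj}
Fix $\theta>1/\log3$, and condition $\bn$ on $\omega(\bn)=\lfloor\theta\log\log x\rfloor$. Then $\Pi_{\bn}$ converges to a mixed Poisson process whose rate is given by \eqref{def:rho}, with each $U_j$ replaced by $U_j^{1/\theta}$.
\end{conj}

\subsection{Related literature}

Counts of close pairs of divisors of a typical integer are studied in \cite{HT,RT,RST}. For clusters of $k\ge3$ divisors, Ford, Green and Koukoulopoulos \cite{FGK} related the analogue of the exponent in \eqref{erdos} to equal subset sums in a random set. Their conjectured formula for that exponent is proved in the recent preprints of Mao and Song \cite{MS} and of Hou and Zhao \cite{HZ}. These results concern the power of $\log n$, and for $k=2$ they give \eqref{erdos}.

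For independent, identically distributed weights, the problem of the smallest signed sums is the number partitioning problem. Poisson limits there were proved by Borgs, Chayes and Pittel \cite{BCP} and by Borgs, Chayes, Mertens and Nair \cite{BCMN}. In an arithmetic setting, Kurlberg and Lester \cite{KL} established Poisson spacings for lattice points on typical circles. Our weights $\log p$ are spread over about $\log\log x$ orders of magnitude, with a few in each. This is why the rate in Theorem \ref{thm:main} stays random.

The analogue of $\mu_W$ with coefficients in $\{0,1\}$ appears in Arratia's survey \cite{Ar}. That survey also records a result of Peres on square-integrable densities, in the spirit of Lemma \ref{lem:ac} below.

\subsection{Organization}

After an outline in \S\ref{sec:ideas}, we identify in \S\ref{sec:meso} the density of $\cR(\bn)$ near the origin at intermediate scales. Theorems \ref{thm:main} and \ref{thm:scales} and Corollary \ref{cor:main} are proved in \S\ref{sec:poisson}. Both sections use estimates on prime factors whose proofs are collected in \S\ref{sec:anatomy}. Appendix \ref{sec:rho} treats the positivity and the tail of $\rho$.

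\subsection{Notation}

The symbols $\ll$ and $O(\cdot)$ have their usual meaning, and subscripts list the parameters on which the constant may depend. We write $\oP(1)$ for a term tending to $0$ in probability, and \emph{a.a.s.}\ for ``with probability $1-o(1)$''. We always take $x$ large in terms of the fixed parameters. Set
\[
\ell:=\log x,\qquad L:=\log\ell,\qquad h_0:=\ell^{-1/100},
\]
\[
v_j:=\exp(\ell e^{-j}),\qquad j_*:=\lfloor L-\sqrt L\rfloor,\qquad v_*:=v_{j_*},
\]
so that $e^{\sqrt L}\le\log v_*<e^{\sqrt L+1}$. We factor $n=n_{\le v}\,n_{>v}$ according to whether the primes are at most $v$ or exceed $v$. For a finite measure $\mu$ on $\R$, let
\[
D_h\mu(s):=\frac{\mu([s-h,s+h])}{2h},\qquad \widehat\mu(t):=\int e^{its}\,d\mu(s).
\]
Note that $\mu_{mn}=\mu_m*\mu_n$ for coprime $m,n$.

\subsubsection*{Standard facts}

We use the prime number theorem with its classical error term: for absolute constants $c>0$ and $c'$,
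\begin{equation}\label{PNT}
\pi(e^u)=\operatorname{li}(e^u)+O(e^{u-c\sqrt u}),\qquad\sum_{p\le e^u}\frac1p=\log u+c'+O(e^{-c\sqrt u}).
\end{equation}
Since $\P(d\mid\bn)\le1/d$, for $v\ge2$ we have
\begin{equation}\label{easy}
\E\log\bn_{\le v}\ll\log v,\qquad\P(\bn_{>v}\text{ is not squarefree})\ll1/v.
\end{equation}
If $\cQ$ is a set of primes up to $x$ with $\sum_{p\in\cQ}1/p\to\infty$, then by the Tur\'an--Kubilius inequality $\bn$ has $(1+\oP(1))\sum_{p\in\cQ}1/p$ prime factors in $\cQ$. In particular
\begin{equation}\label{Tsize}
\omega(\bn)=(1+\oP(1))L,\qquad T(\bn)=\ell^{\log3+\oP(1)}.
\end{equation}

\section{Some ideas of the proof}\label{sec:ideas}

By Proposition \ref{prop:rho} the limiting process has infinite mean, so moments can only be computed after conditioning. We condition on the small prime factors of $\bn$, and on the logarithms of the other prime factors rounded to a precision $L^{-O(1)}$. We call these data the \emph{environment}. The rounding is fine enough that the constraint $\bn\le x$ disappears, and the rounding errors are independent and almost uniform. Yet they are far larger than the scale $\ell^{1-\log3}$ of the smallest gap. The device of freezing rounded positions and drawing independence from the rounding errors is used by Cook and Gu \cite{CG} for Poissonian log-correlated fields.

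The first task is to show that the environment fixes a single density for $\cR(\bn)$ throughout a long window around the origin. A mean square bound for the Fourier transform, of the kind introduced by Maier and Tenenbaum \cite{MT}, shows that $\mu_m$ is flat near \emph{most} points for typical $m$. It says nothing about a given point. We therefore split off the prime factors $p_1,\dots,p_J$ of $\bn$ that exceed roughly $x^\vt$, and let $m$ be the cofactor. Ratios near $0$ come from points of $\cR(m)$ near the sums $\sum\sigma_i\log p_i$. When the signs $\sigma_i$ are not all equal, such a sum is spread out even for fixed $m$, so the mean square bound applies. The remaining ratios are discarded by a first moment estimate. As in \cite{EH}, this estimate is restricted to integers whose number of large prime factors stays above a barrier.

The second task is to compute factorial moments given the environment. As in \cite{BCP,BCMN}, we sort tuples of exponent vectors by their rank. We single out about $\sqrt L$ prime factors of moderate size, and round them more coarsely than the others. Flatness implies that the exponents of these primes are equidistributed among the ratios near $0$. Hence in almost every $k$-tuple of such ratios, each member involves one of these primes that the other members do not involve, and the moment factorizes. The other tuples form a proportion $e^{-c_k\sqrt L}$, which outweighs any power of $L$ lost in estimating them.

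\section{The density at intermediate scales}\label{sec:meso}

Fix $\vt\in(0,1/10)$ and put $y:=\exp\lfloor\vt\ell\rfloor$. If $n\le x$ and $n_{>y}=p_1\cdots p_J$ is squarefree, then $J\le2/\vt$, and we set
\[
\Sigma(n):=\Big\{\sum_{i\le J}\sigma_i\log p_i:\ \sigma\in\{-1,0,1\}^J\text{ is not constant}\Big\}.
\]
This set is empty if $J\le1$. We also take it to be empty if $n_{>y}$ is not squarefree. Let
\[
\cR^*(n):=\Sigma(n)+\cR(n_{\le y}),
\]
a symmetric subset of $\cR(n)\setminus\{0\}$. Let $\lambda_n$ be the measure giving mass $\ell/T(n)$ to each point of $\cR^*(n)$. Finally, put
\[
\rho_h(n):=\frac{\ell\,N(n,h)}{h\,T(n)},\qquad\rho^*_h(n):=D_h\lambda_n(0)=\frac{\ell\,\#(\cR^*(n)\cap(0,h])}{h\,T(n)}\le\rho_h(n).
\]
The next two propositions are proved in \S\ref{sec:anatomy}.

\begin{prop}[Discarded ratios]\label{prop:discard}
Fix $\eps>0$ and $C\ge1$. Let $h$ be either a number in $[1/\ell,\ell/10]$ or the random variable $C\ell/T(\bn)$. Then
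\[
\lim_{\vt\to0}\ \limsup_{x\to\infty}\ \sup_h\ \P\big(\rho_h(\bn)-\rho_h^*(\bn)>\eps\big)=0.
\]
\end{prop}

\begin{prop}[Flatness]\label{prop:flat}
Fix $\vt$ and $\eps>0$. Let $\cQ$ be a set of primes up to $v_*$, possibly empty, and let $n^\circ$ be the largest divisor of $n$ with no prime factor in $\cQ$. There is an event $\cG$ of probability at least $1-\eps$ such that, whenever $1\le H\le\ell$, $h_0\le h\le H$ and $|u|\le H$,
\[
\E\Big[\big|D_h\lambda_{\bn^\circ}(u)-D_1\lambda_{\bn^\circ}(0)\big|;\ \cG\Big]\ll_{\vt,\eps}(H/\ell)^{1/100}.
\]
\end{prop}

Choose $\vt$ by Proposition \ref{prop:discard}, and then apply Proposition \ref{prop:flat} with $\cQ=\emptyset$, $u=0$ and $H=\eta\ell$. We find that for every $\eps>0$,
\begin{equation}\label{cauchy}
\lim_{\eta\to0}\ \limsup_{x\to\infty}\ \sup_{h_0\le h\le\eta\ell}\P\big(|\rho_h(\bn)-\rho_1(\bn)|>\eps\big)=0.
\end{equation}

\begin{lemma}[Limit of the density]\label{lem:limit}
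The limit \eqref{def:rho} exists in probability and is finite, and $(\rho_1(\bn),G(\bn))\Rightarrow(\rho,G)$.
\end{lemma}

\begin{proof}
Let $\bar\mu_{\bn}$ be the image of $\mu_{\bn}$ under $r\mapsto r/\ell$. For fixed $k$, a.a.s.\ each of $P_1,\dots,P_k$ divides $\bn$ exactly once. A sample from $\bar\mu_{\bn}$ can then be coupled with $\sum_{i\le k}\epsilon_i\log P_i/\ell$ so that the two differ by at most $1-\sum_{i\le k}\log P_i/\ell$. Since $\sum_jW_j=1$, Billingsley's theorem shows that $\bar\mu_{\bn}\Rightarrow\mu_W$ as random probability measures.

The same holds conditionally on $d\mid\bn$ for any fixed $d$, because $\bn/d$ is then uniform in $[1,x/d]$. By inclusion--exclusion, $\bar\mu_{\bn}$ is asymptotically independent of the exponents in $\bn$ of any fixed finite set of primes. By \eqref{easy}, $G(\bn)=G(\bn_{\le v})$ with probability $1-O(1/v)$. Therefore
\begin{equation}\label{macro}
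(\bar\mu_{\bn},G(\bn))\Longrightarrow(\mu_W,G).
\end{equation}

The measure $\mu_W$ is an infinite convolution of measures whose atoms have mass $1/3$, so it has no atoms by L\'evy's criterion. Also $\rho_{\eta\ell}(\bn)=D_\eta\bar\mu_{\bn}(0)+\oP(1)$ for fixed $\eta$. Hence $\rho_{\eta\ell}(\bn)\Rightarrow D_\eta\mu_W(0)$, jointly with $G(\bn)$ and jointly over finitely many $\eta$. Now \eqref{cauchy} shows that $D_\eta\mu_W(0)$ is Cauchy in probability as $\eta\to0$, so it has a finite limit $\rho$. A second use of \eqref{cauchy} gives the convergence of $(\rho_1(\bn),G(\bn))$.
\end{proof}

\section{Poisson statistics}\label{sec:poisson}

\subsection{The environment}

We keep $\vt$ fixed. Put $M:=\lfloor L\rfloor$ and
\[
z:=\exp(M^3),\qquad z':=\exp\lfloor e^{\sqrt L}\rfloor,\qquad w:=M^{-2},\qquad w':=M^{-4},\qquad H:=e^{2\sqrt L}.
\]
Then $z<z'\le v_*<y$. The primes in $(z,z']$ are called \emph{special}. In this section $n^\circ$ denotes $n$ with its special prime factors removed.

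Cut $(\log z,\log z']$ into intervals of length $w$, and $(\log z',\infty)$ into intervals of length $w'$, all open on the left and closed on the right. We call them \emph{cells}, and those of the first kind \emph{special cells}. Note that $\log y$ is an endpoint of a cell. The \emph{environment} of $n$ consists of $n_{\le z}$ and the list, with multiplicity, of the cells occupied by the logarithms of the prime factors of $n_{>z}$.

We call $n$ \emph{regular} if the following hold.
\begin{enumerate}
\item[(R1)] No cell is occupied twice, $\omega(n)\le2L$, and $n\le xe^{-1/L}$. The number $K$ of special prime factors of $n$ lies in $[\frac12\sqrt L,2\sqrt L]$.
\item[(R2)] Distinct points of $\cR(n_{\le z})$ are more than $\ell^{-1/200}$ apart.
\item[(R3)] With $\Lambda:=D_1\lambda_{n^\circ}(0)$, we have $|D_{w'}\lambda_{n^\circ}(u)-\Lambda|\le1/L$ for all $u\in2w'\Z\cap[-H,H]$.
\end{enumerate}
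Condition (R2) is supplied by the next lemma, proved in \S\ref{sec:anatomy}.

\begin{lemma}[Small primes]\label{lem:small}
A.a.s., distinct points of $\cR(\bn_{\le v_*})$ are more than $\ell^{-1/200}$ apart.
\end{lemma}

\begin{lemma}[Regular integers]\label{lem:regular}
The integer $\bn$ is regular a.a.s. If $n$ is regular and $n'$ has the same environment, then $n'\le x$, $T(n')=T(n)$ and $G(n')=G(n)$. Moreover, with $\Lambda$ as in \textup{(R3)},
\begin{equation}\label{flat}
\lambda_{(n')^\circ}(I)=\Big(\Lambda+O\Big(\frac{1+\Lambda}L\Big)\Big)|I|
\end{equation}
for all intervals $I\subset[-H/2,H/2]$ with $|I|\ge w/2$, and
\begin{equation}\label{Lambda}
\rho_1^*(n')=\Lambda+O\Big(\frac{1+\Lambda}L\Big).
\end{equation}
\end{lemma}

\begin{proof}
The sum of $1/p$ over the primes of any one cell is $O(w/M^3)$. So the probability that some cell is occupied twice is $O(Lw/M^3)$. The rest of (R1) holds a.a.s.\ by the Tur\'an--Kubilius inequality, and (R2) holds a.a.s.\ by Lemma \ref{lem:small}. By Proposition \ref{prop:flat}, Markov's inequality and a union bound, (R3) fails with probability at most
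\[
\eps+O_{\vt,\eps}\big(HL^5(H/\ell)^{1/100}\big)=\eps+o(1),
\]
and $\eps$ is arbitrary.

Now let $n$ and $n'$ be as stated. Then $|\log(n'/n)|\le Kw+2Lw'\le1/L$, so $n'\le x$. The claims about $T$ and $G$ hold because no cell is occupied twice.

Passing from $n$ to $n'$ moves each atom of $\lambda_{n^\circ}$ by at most $2Lw'$, and keeps its mass. The intervals $[u-w',u+w']$ with $u\in2w'\Z$ tile the line. Their endpoints are nonzero rationals, so they are not logarithms of rationals and carry no mass. Hence $\lambda_{(n')^\circ}(I)$ lies between the $\lambda_{n^\circ}$-measures of two unions of tiles, each of length $|I|+O(Lw')=(1+O(1/L))|I|$. Now \eqref{flat} follows from (R3).

Finally, $\lambda_{n'}=\lambda_{(n')^\circ}*\mu_q$, where $q=n'/(n')^\circ$ satisfies $\log q\le K\log z'\le H/4$. Averaging \eqref{flat} over translates of $[-1,1]$ gives \eqref{Lambda}.
\end{proof}

An environment is called \emph{regular} if it belongs to some regular integer. For each regular environment we fix one such integer $n$, and this defines $\Lambda$. We write $T=T(n)$, and we use $\Penv$ and $\Eenv$ for conditioning on the environment of $\bn$.

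By Lemma \ref{lem:regular}, every integer with a regular environment is at most $x$. So under $\Penv$ the prime factors of $\bn_{>z}$ are independent, and each is uniform among the primes of its cell. By \eqref{PNT}, the prime $p$ in a cell $\Gamma$ satisfies
\begin{equation}\label{uniform}
\Penv(\log p\in I)=(1+O(w))\frac{|I|}{|\Gamma|}+O(\ell^{-3})\qquad\text{for all intervals }I\subset\Gamma.
\end{equation}

\subsection{Quenched moments and the main theorems}

Fix $C\ge1$. Let $g:\R\to[0,1]$ be a finite linear combination of indicators of intervals $(\alpha,\beta]\subset(0,C]$. For $\delta>0$ set
\[
S_k(\delta):=\sum_{\substack{r_1,\dots,r_k\in\cR^*(\bn)\\ \text{distinct}}}\ \prod_{l=1}^kg(r_l/\delta).
\]

\begin{prop}[Quenched factorial moments]\label{prop:moments}
Fix $\vt$, $g$, $k\ge1$ and $R>0$. Uniformly over regular environments with $\Lambda\le R$, and over $\delta\in[1/\ell,h_0]$ such that $b:=\delta T/\ell\ge1$, we have
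\[
\Eenv S_k(\delta)=b^k\Big(\Big(\Lambda\int g\Big)^k+o(1)\Big).
\]
\end{prop}

We first deduce the results of the introduction. Since $\rho_1^*\le\rho_1$, Lemma \ref{lem:limit} and \eqref{Lambda} show that $\Lambda$ is tight and that
\begin{equation}\label{Lambda2}
\Lambda=\rho_1^*(\bn)+\oP(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\delta=\ell/T(\bn)$. Then $b=1$, and $\delta\in[1/\ell,h_0]$ a.a.s.\ by \eqref{Tsize}. With $S_0:=1$, the Bonferroni inequalities give
\[
\bigg|\prod_{r\in\cR^*(\bn)}\big(1-g(r/\delta)\big)-\sum_{k<k_0}\frac{(-1)^k}{k!}S_k(\delta)\bigg|\le\frac{S_{k_0}(\delta)}{k_0!}.
\]
Apply Proposition \ref{prop:moments} and let $k_0\to\infty$. Uniformly over regular environments with $\Lambda\le R$, the conditional expectation of the product is $\exp(-\Lambda\int g)+o(1)$.

Let $\Phi$ be a bounded Lipschitz function on $\R^2$. A regular environment determines $G(\bn)$. Using \eqref{Lambda2} and letting $R\to\infty$, we obtain
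\[
\E\Big[\Phi\big(\rho_1^*(\bn),G(\bn)\big)\prod_{r\in\cR^*(\bn)}\big(1-g(r/\delta)\big)\Big]=\E\Big[\Phi\big(\rho_1^*(\bn),G(\bn)\big)e^{-\rho_1^*(\bn)\int g}\Big]+o(1).
\]
For $h=C\delta$, the quantity $C(\rho_h-\rho_h^*)$ is the number of points of $\cR(\bn)\setminus\cR^*(\bn)$ in $(0,C\delta]$. So Proposition \ref{prop:discard}, with this $h$ and with $h=1$, lets us erase all the stars. The limit superior of the resulting error tends to $0$ with $\vt$. By Lemma \ref{lem:limit},
\[
\E\Big[\Phi\big(\rho_1(\bn),G(\bn)\big)\prod_{r\in\cR(\bn)}\big(1-g(r/\delta)\big)\Big]\longrightarrow\E\Big[\Phi(\rho,G)e^{-\rho\int g}\Big].
\]
Take $g=\sum_i(1-t_i)\mathbf 1_{I_i}$ with disjoint intervals $I_i$ and $t_i\in[0,1]$. The last display is then the convergence of the joint generating function of the counts in the $I_i$. This proves the theorem with $\ell$ in place of $\log\bn$. The two normalizations are equivalent, because $\log\bn/\ell\to1$ in probability and $\Pi$ has no fixed atoms.
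\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The quantity $3^{\omega(n)}E(n)/\log n$ is the first point of $\Pi_n$ divided by $G(n)$. By Theorem \ref{thm:main} its limit law, given $(\rho,G)$, is exponential with rate $\rho G\in(0,\infty)$. This gives $F$ and its first properties. By Proposition \ref{prop:rho}, the function $\phi(t):=1-\E e^{-t\rho}$ satisfies $\phi(t)\sim c_0\Gamma(1-\kappa)t^\kappa$ as $t\downarrow0$, and hence $\phi(t)\ll t^\kappa$ for all $t>0$. Since $F(t)=\E\phi(tG)$ and $\E G<\infty$, dominated convergence completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scales}]
As $\rho>0$ almost surely, it is enough to show that $\rho_h(\bn)=\rho_1(\bn)+\oP(1)$. For those $x$ with $h\ge h_0$ this follows from \eqref{cauchy}.

Suppose that $h<h_0$. The hypothesis and \eqref{Tsize} give $h\ge1/\ell$. Apply Proposition \ref{prop:moments} with $\delta=h$, $g=\mathbf 1_{(0,1]}$ and $k=1,2$. The variable $\rho_h^*(\bn)=S_1(h)/b$ has conditional mean $\Lambda+o(1)$ and conditional variance $O_R(1/b)+o(1)$. Since $b\to\infty$ in probability, \eqref{Lambda2} gives $\rho_h^*(\bn)=\rho_1^*(\bn)+\oP(1)$. Proposition \ref{prop:discard} removes the stars.
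\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moments}]
Constants may now depend on $\vt,g,C,k,R$. Index the occupied cells by $i$, and let $p_i$ be the random prime in cell $i$. A \emph{configuration} is a pair $c=(a,e)$, where $a\in\cR(n_{\le z})$, and $e=(e_i)$ has entries in $\{-1,0,1\}$ and is not constant on the cells above $\log y$. Its value is
\[
X(c):=a+\sum_ie_i\log p_i .
\]
The map $X$ is a bijection from configurations onto $\cR^*(\bn)$. So $S_k(\delta)$ is a sum over $k$-tuples of distinct configurations, and this index set depends only on the environment.

The \emph{pattern} of $c$ is the restriction of $e$ to the $K$ occupied special cells. A $d$-tuple of patterns $(\sigma^1,\dots,\sigma^d)$ is \emph{rich} if every vector in $\{-1,0,1\}^d$ equals $(\sigma^1_i,\dots,\sigma^d_i)$ for some special $i$. A tuple of configurations is rich if its tuple of patterns is. The proportion of $d$-tuples of patterns that are not rich is at most
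\begin{equation}\label{poor}
3^d(1-3^{-d})^K\le3^d\exp\big(-\tfrac12\,3^{-d}\sqrt L\big).
\end{equation}

\begin{claim}[Rich tuples]\label{claim:rich}
The rich tuples contribute $b^k((\Lambda\int g)^k+o(1))$ to $\Eenv S_k(\delta)$.
\end{claim}

\begin{claim}[Other tuples]\label{claim:poor}
The other tuples contribute $o(b^k)$.
\end{claim}

Adding the two contributions gives the proposition.
\end{proof}

\subsection{Rich tuples (Proof of Claim \ref{claim:rich})}

Fix a rich tuple of patterns $(\sigma^1,\dots,\sigma^k)$. These patterns are distinct, so configurations carrying them are automatically distinct. Their contribution to $S_k(\delta)$ is therefore
\begin{equation}\label{product}
\prod_{l=1}^k\ \sum_{r\in\cR^*(\bn^\circ)}g\bigg(\frac{r+\sum_i\sigma^l_i\log p_i}{\delta}\bigg).
\end{equation}
For each $l$, choose a special cell $i_l$ at which $(\sigma^1_i,\dots,\sigma^k_i)$ is the $l$th standard basis vector. Condition further on all the primes except $p_{i_1},\dots,p_{i_k}$. This fixes $\bn^\circ$. The $l$th factor of \eqref{product} then depends only on $p_{i_l}$, so the factors are independent.

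Each factor has the form $\sum_rg((r+s+\log p)/\delta)$, where $s$ is fixed and $p$ is the prime in a special cell $\Gamma$. Here $s+\Gamma\subset[-H/4,H/4]$. To compute its mean we may assume, by linearity, that $g=\mathbf 1_{(\alpha,\beta]}$. Put $I_r:=(\alpha\delta,\beta\delta]-r-s$. By \eqref{uniform}, the probability that $\log p\in I_r$ is
\[
(1+o(1))(\beta-\alpha)\,\delta/w
\]
when $I_r\subset\Gamma$. It is at most this when $I_r$ meets $\Gamma$, and it is zero otherwise. Each of the two conditions on $I_r$ says that $r$ lies in a certain interval of length $w+O(\delta)=(1+o(1))w$. The atoms of $\lambda_{\bn^\circ}$ have mass $3^K\ell/T$. So by \eqref{flat}, each condition holds for $(\Lambda+o(1))\,wT/(3^K\ell)$ values of $r$.

Hence each factor has mean $3^{-K}b\,(\Lambda\int g+o(1))$, uniformly in the conditioning. By \eqref{poor} there are $(1-o(1))3^{Kk}$ rich tuples of patterns, and the claim follows. \qed

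\subsection{Other tuples (Proof of Claim \ref{claim:poor})}

Call a tuple of distinct configurations \emph{feasible} if, with positive probability under $\Penv$, all of its values lie in $(0,C\delta]$. Only feasible tuples contribute.

Over the integers with the given environment, the value of a configuration varies by at most $1/L$. So each member of a feasible tuple has value in $[-1,1]$ at the fixed integer $n$. By \eqref{flat}, for each pattern there are $O(3^{-K}T/\ell)$ configurations with this property. By \eqref{poor}, for $d\le k$ the number of feasible $d$-tuples that are not rich is
\begin{equation}\label{count}
\ll(T/\ell)^d\exp\big(-\tfrac12\,3^{-k}\sqrt L\big).
\end{equation}

Let $(c^1,\dots,c^k)$ be feasible and not rich, and write $c^l=(a^l,e^l)$. Let $d\ge1$ be the rank of $e^1,\dots,e^k$. After reordering, $e^1,\dots,e^d$ are linearly independent. For $l>d$ write $e^l=\sum_{j\le d}t_{lj}e^j$. By Cramer's rule, the $t_{lj}$ lie in a finite set depending only on $k$. Evaluating at an outcome where all the values lie in $(0,C\delta]$, we get
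\begin{equation}\label{small-part}
a^l-\sum_{j\le d}t_{lj}a^j=X(c^l)-\sum_{j\le d}t_{lj}X(c^j)=O(\delta).
\end{equation}
Since $\delta\le\ell^{-1/100}$, condition (R2) leaves at most one choice for $a^l$. So $(c^1,\dots,c^d)$ determines the whole tuple up to $O(1)$ possibilities.

We next show that $(c^1,\dots,c^d)$ is not rich. This is clear if $d=k$. Suppose that $d<k$ and that it is rich. Then $\sum_jt_{kj}\pi_j\in\{-1,0,1\}$ for every $\pi\in\{-1,0,1\}^d$. Taking $\pi$ to be a basis vector gives $t_{kj}\in\{-1,0,1\}$, and taking $\pi_j=t_{kj}$ shows that at most one $t_{kj}$ is nonzero. As $e^k\ne0$, we have $e^k=\pm e^j$ for some $j\le d$. By \eqref{small-part}, (R2) and the symmetry of $\cR(n_{\le z})$, also $a^k=\pm a^j$ with the same sign. The plus sign contradicts $c^k\ne c^j$. The minus sign gives $X(c^k)=-X(c^j)$, which contradicts feasibility.

Finally, choose $d$ cells on which $e^1,\dots,e^d$ form an invertible matrix, and condition on the primes in all other cells. The inverse matrix has entries $O(1)$. So the event $X(c^1),\dots,X(c^d)\in(0,C\delta]$ confines each of the $d$ remaining logarithms to an interval of length $O(\delta)$. By \eqref{uniform} it has probability $O((\delta/w')^d)$. With \eqref{count} and $b\ge1$, the total contribution is
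\[
\ll\sum_{d=1}^kb^dL^{4d}\exp\big(-\tfrac12\,3^{-k}\sqrt L\big)=o(b^k).
\]
This proves the claim. \qed

\section{Estimates on prime factors}\label{sec:anatomy}

Here we prove Lemma \ref{lem:small} and Propositions \ref{prop:discard} and \ref{prop:flat}. Nothing in this section depends on \S\ref{sec:poisson}.

\subsection{Small primes (Proof of Lemma \ref{lem:small})}

Let $z_0:=\exp(L^{3/4})$. By \eqref{easy}, a.a.s.\ $\bn_{\le z_0}\le\ell^{1/500}$ and $\bn_{>z_0}$ is squarefree. The difference of two distinct points of $\cR(\bn_{\le v_*})$ is $\sum_{q\le v_*}e_q\log q$, where $e\ne0$ and $\prod_qq^{\lceil|e_q|/2\rceil}$ divides $\bn$.

If $e$ is supported on primes up to $z_0$, the difference is $\log(u/u')$ for distinct positive integers $u,u'\le\ell^{1/250}$. Its absolute value is then at least $\ell^{-1/250}$.

Otherwise $e_p\in\{\pm1,\pm2\}$ for some $p>z_0$. Fix $e_p$ and the rest of the sum. A difference of size at most $\ell^{-1/200}$ confines $\log p$ to an interval of length at most $2\ell^{-1/200}$. The sum of $1/p$ over such $p$ is $O(\ell^{-1/200}+1/z_0)$, even if we sum over all integers. So the probability that such a vector $e$ exists is
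\[
\ll\frac1{z_0}\prod_{q\le v_*}\Big(1+\frac4{q-1}\Big)\ll\exp\big(4\sqrt L-L^{3/4}\big)=o(1).
\]
This proves the lemma. \qed

\subsection{An independent model and a barrier}

Let $\bfm:=\prod_{p\le x}p^{\nu_p}$. For $m$ free of primes exceeding $x$, and for $p\le x$,
\begin{equation}\label{harmonic}
\P(\bfm=m)\asymp\frac1{m\ell},\qquad\P(\bfm=pm)=\frac1p\,\P(\bfm=m).
\end{equation}
Write $\bn^-:=\bn/P_1$, and fix $\gamma\in(0,1)$. There are $O(x/(m\gamma\ell))$ primes in $(x^\gamma,x/m]$. Together with \eqref{easy}, this gives for any $f\ge0$ that
\begin{equation}\label{transfer}
\E\big[f(\bn^-);\ P_1>x^\gamma\big]\ll\gamma^{-1}\E f(\bfm),\qquad\P(P_1\le x^\gamma)\ll\gamma+o(1).
\end{equation}
Let $\omega_j(m):=\omega(m_{>v_j})$, and for $B\ge1$ define
\[
\cG_B:=\big\{m:\ 3^{-\omega_j(m)}\le Be^{-1.04j}\ \text{ for all }0\le j\le j_*\big\}.
\]

\begin{lemma}[Barrier]\label{lem:barrier}
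We have $\lim_{B\to\infty}\limsup_{x\to\infty}\P(\bfm\notin\cG_B)=0$. The same holds with $\bn^-$ or $\bn$ in place of $\bfm$, and with $\bn_{\le y}$ when $\vt$ is fixed.
\end{lemma}

\begin{proof}
Put $t=0.95$, so that $t\log3>1.04$. If the condition fails at $j$, then $\omega_j<tj-\log B/\log3$. Also
\[
\E t^{\omega_j(\bfm)}=\prod_{v_j<p\le x}\Big(1-\frac{1-t}p\Big)\ll e^{-(1-t)j}.
\]
Since $1-t+t\log t>10^{-3}$, Markov's inequality bounds the probability of failure at $j$ by $O(t^{\log B/\log3}e^{-j/1000})$. Summing over $j$ gives the claim for $\bfm$. It passes to $\bn^-$ by \eqref{transfer}, and to $\bn$ because $\omega_j(\bn)\ge\omega_j(\bn^-)$. Lastly, $\omega_j(\bn_{\le y})\ge\omega_j(\bn)-2/\vt$.
\end{proof}

\subsection{Discarded ratios (Proof of Proposition \ref{prop:discard})}

Write $h=h(\bn)$, where $h(m)$ is either constant or equal to $C\ell/T(m)$. By \eqref{easy} and \eqref{Tsize}, a.a.s.\ $\bn_{>v_*}$ is squarefree, $T(\bn)\le\ell^2$ and $h\le\ell/10$. In that case
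\[
\cR(\bn)\setminus\cR^*(\bn)=\cR(\bn_{\le y})+\{0,\pm\log\bn_{>y}\}.
\]
With probability $1-O(\vt)-o(1)$ we have $\log\bn_{\le y}\le\ell/3$ and $\log\bn\ge0.9\ell$. The two shifted copies of $\cR(\bn_{\le y})$ then miss $[-\ell/10,\ell/10]$. It remains to count the points of $\cR(\bn_{\le y})$ in $(0,h]$, each with weight $\ell/(hT(\bn))$.

Consider first the points of $\cR(\bn_{\le v_*})$. On the event of Lemma \ref{lem:small}, there are none in $(0,h]$ if $h\le\ell^{-1/200}$. For larger $h$, and $\bn\in\cG_B$ with $B$ fixed, their total weight is at most $\ell^{1.005}Be^{-1.04j_*}=o(1)$.

The other points have total weight $Z(\bn)$, where
\[
Z(m):=\frac{\ell}{h(m)T(m)}\,\#\big\{r\in\cR(m_{\le y})\setminus\cR(m_{\le v_*}):\ 0<r\le h(m)\big\}.
\]
Let $\cG_B'$ be the set of $m\in\cG_B$ such that $m_{>v_*}$ is squarefree and $T(m)\le\ell^2$. We claim that
\begin{equation}\label{Zmean}
\E\big[Z(\bfm);\ \bfm\in\cG_B'\big]\ll B\vt^{1/25}.
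\end{equation}

Let $m\in\cG_B'$, let $r$ be counted in $Z(m)$, and let $p$ be the largest prime with nonzero exponent in $r$. Then $v_{j+1}<p\le v_j$ for some $j<j_*$ with $e^{-j-1}<\vt$. Also $m=pm'$ with $p\nmid m'$, and one of $\pm r$ lies in $\log p+\cR(m'_{\le v_j})$. Since $T(m)=3T(m')$, we can write $h(m)=h'(m')$ for a function $h'\ge1/\ell$ that does not depend on $p$. Using $T(m'_{\le v_j})/T(m)\le3^{-\omega_j(m)}$, we get
\[
Z(m)\le2B\ell\sum_je^{-1.04j}\sum_{\substack{v_{j+1}<p\le v_j\\ m=pm'}}D_{h'(m')}\mu_{m'_{\le v_j}}(\log p).
\]
By \eqref{PNT}, for every probability measure $\mu$, every $h'\ge1/\ell$ and every $j<j_*$,
\[
\sum_{v_{j+1}<p\le v_j}\frac1p\,D_{h'}\mu(\log p)\ll\frac{e^j}{\ell}.
\]
So by the second identity in \eqref{harmonic}, the left side of \eqref{Zmean} is $\ll B\sum_je^{-j/25}$, where the sum runs over $j$ with $e^{-j-1}<\vt$. This proves \eqref{Zmean}.

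Let $\vt<\gamma$. If $P_1>x^\gamma$, then $Z(\bn)\le Z(\bn^-)$ for either choice of $h$, because $T(\bn^-)\le T(\bn)$. By \eqref{transfer} and \eqref{Zmean},
\[
\P(Z(\bn)>\eps/2)\ll\gamma+\P(\bn^-\notin\cG_B)+\frac{B\vt^{1/25}}{\gamma\eps}+o(1).
\]
Let $x\to\infty$, then $\vt\to0$, and finally $B\to\infty$ and $\gamma\to0$. Lemma \ref{lem:barrier} completes the proof. \qed

\subsection{Flatness (Proof of Proposition \ref{prop:flat})}

We need two lemmas. The first is a version of the mean square estimate of \cite{MT}. For $A\ge1$ let
\[
\cI_m(A):=\ell\int_{|t|\ge A/\ell}\big|\widehat\mu_{m_{>v_*}}(t)\big|^2\min\{1,(h_0t)^{-2}\}\,dt .
\]

\begin{lemma}[Fourier tail]\label{lem:fourier}
For $A,B\ge1$ we have $\E[\cI_{\bfm}(A);\ \bfm\in\cG_B]\ll B(A^{-1/25}+\ell^{-1/50})$.
\end{lemma}

\begin{proof}
Let $1/\ell\le|t|\le\ell^2$ and $j:=\min\{j_*,\lfloor\log(|t|\ell)\rfloor\}$, so that $|t|\log v_j\ge1$. We have $\widehat\mu_p(t)=(1+2\cos(t\log p))/3$. By independence,
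\[
\E\Big[3^{\omega_j(\bfm)}\big|\widehat\mu_{\bfm_{>v_j}}(t)\big|^2\Big]=\prod_{v_j<p\le x}\Big(1+\frac{4\cos(t\log p)+2\cos(2t\log p)}{3p}+O(p^{-2})\Big).
\]
This product is $O(1)$. Indeed, \eqref{PNT} and partial summation give, for $a=1,2$,
\[
\sum_{v_j<p\le x}\frac{\cos(at\log p)}p=\int_{\log v_j}^{\ell}\frac{\cos(atu)}u\,du+o(1)=O(1).
\]
As $|\widehat\mu_{m_{>v_*}}|\le|\widehat\mu_{m_{>v_j}}|$, the definition of $\cG_B$ yields
\[
\E\Big[\big|\widehat\mu_{\bfm_{>v_*}}(t)\big|^2;\ \bfm\in\cG_B\Big]\ll Be^{-1.04j}\ll B\big((|t|\ell)^{-1.04}+e^{-1.04j_*}\big).
\]
Integrate this, and use $|\widehat\mu|\le1$ for $|t|>\ell^2$. The result is
\[
\ll BA^{-1/25}+B\ell e^{-1.04j_*}h_0^{-1}+\ell^{-1}h_0^{-2}\ll B\big(A^{-1/25}+\ell^{-1/50}\big).\qedhere
\]
\end{proof}

\begin{lemma}[Spreading by large primes]\label{lem:spread}
Let $m\le x$ be free of primes exceeding $y$, and let $I$ be an interval of length $1/\ell$. Then
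\[
\E\big[\#(\Sigma(\bn)\cap I);\ \bn_{\le y}=m\big]\ll_\vt\ell^{-2}\,\P(\bfm=m).
\]
\end{lemma}

\begin{proof}
Fix $2\le J\le2/\vt$ and a nonconstant $\sigma\in\{-1,0,1\}^J$. We count the tuples of primes $p_1,\dots,p_J>y$ with $mp_1\cdots p_J\le x$ and $\sum\sigma_i\log p_i\in I$. After relabelling, and replacing $(\sigma,I)$ by $(-\sigma,-I)$ if necessary, $(\sigma_1,\sigma_2)$ is $(1,0)$ or $(1,-1)$. Fix $p_3,\dots,p_J$ and put $X:=x/(mp_3\cdots p_J)$. The conditions become
\[
p_1p_2\le X,\qquad\log p_1+\sigma_2\log p_2\in[s,s+1/\ell]
\]
for some $s$. We use \eqref{PNT}, with constants depending on $\vt$.

If $\sigma_2=0$, each $p_1$ allows $O(X/(p_1\ell))$ choices of $p_2$, and the sum of $1/p_1$ is $O(\ell^{-2})$. If $\sigma_2=-1$, each $p_2$ allows $O(p_2e^s\ell^{-2})$ choices of $p_1$. Also $y<p_2\le(Xe^{-s})^{1/2}$, so the sum of $p_2$ is $O(Xe^{-s}/\ell)$. In both cases there are $O(X\ell^{-3})$ pairs.

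Since $\sum_{y<p\le x}1/p\ll_\vt1$, the expectation in the lemma is $O_\vt(1/(m\ell^3))$. Now apply \eqref{harmonic}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
By Lemma \ref{lem:barrier} we can choose $B=B(\vt,\eps)$ so that $\cG:=\{\bn_{\le y}\in\cG_B\}$ has probability at least $1-\eps$. If $m\le x$ lies in $\cG_B$ and is free of primes exceeding $y$, let
\[
g_m(s):=D_h\mu_{m^\circ}(s-u)-D_1\mu_{m^\circ}(s).
\]
For other $m$ let $g_m:=0$. The measure $\lambda_{n^\circ}$ is $\ell3^{-J}$ times the sum of the translates of $\mu_{(n_{\le y})^\circ}$ by the elements of $\Sigma(n)$. Since $\mu_{m^\circ}$ is symmetric, on $\cG$ we have
\[
\big|D_h\lambda_{\bn^\circ}(u)-D_1\lambda_{\bn^\circ}(0)\big|\le\ell\sum_{s\in\Sigma(\bn)}|g_{\bn_{\le y}}(s)|.
\]
Partition $\R$ into intervals $I$ of length $1/\ell$. The total variation of $g_m$ is at most $2/h_0$, so $\sum_I\sup_I|g_m|\le\ell\|g_m\|_1+2/h_0$. By Lemma \ref{lem:spread}, the expectation to be estimated is
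\begin{equation}\label{L1}
\ll_\vt\E\|g_{\bfm}\|_1+(\ell h_0)^{-1}.
\end{equation}

When $g_m\ne0$, its Fourier transform is
\[
\widehat\mu_{m^\circ}(t)\Big(e^{itu}\,\frac{\sin ht}{ht}-\frac{\sin t}{t}\Big).
\]
The second factor is both $O(H|t|)$ and $O(\min\{1,1/(h_0|t|)\})$. The first is at most $|\widehat\mu_{m_{>v_*}}(t)|$ in absolute value, because $\cQ$ contains no prime above $v_*$. Moreover $g_m$ is supported in $[-3\ell,3\ell]$. By the Cauchy--Schwarz inequality and Plancherel's theorem, for any $A\ge1$,
\[
\|g_m\|_1^2\ll\ell\|g_m\|_2^2\ll A^3(H/\ell)^2+\cI_m(A).
\]
Take $A=(\ell/H)^{1/2}$. By Lemma \ref{lem:fourier} and Jensen's inequality,
\[
\E\|g_{\bfm}\|_1\ll_B(H/\ell)^{1/4}+(H/\ell)^{1/100}+\ell^{-1/100}\ll(H/\ell)^{1/100},
\]
since $1\le H\le\ell$. Inserting this in \eqref{L1} finishes the proof.
\end{proof}

\appendix

\section{The random rate}\label{sec:rho}

Lemma \ref{lem:limit} showed that $\rho$ exists and is finite. We now prove the rest of Proposition \ref{prop:rho}, using only \S\ref{sec:meso} and \S\ref{sec:anatomy}.

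\begin{lemma}[Absolute continuity]\label{lem:ac}
Almost surely, $\mu_W$ has a square-integrable density.
\end{lemma}

\begin{proof}
Fix $1\le A<A'$. A.a.s.\ $P_1$ divides $\bn$ exactly once, and then
\[
\int_{A\le|t|\le A'}|\widehat\mu_{\bn}(t/\ell)|^2\,dt\le\cI_{\bn^-}(A).
\]
By \eqref{macro}, \eqref{transfer} and Lemma \ref{lem:fourier},
\[
\P\Big(\int_{A\le|t|\le A'}|\widehat\mu_W(t)|^2\,dt>1\Big)\ll\gamma+\limsup_{x\to\infty}\P(\bn^-\notin\cG_B)+\frac{B}{\gamma A^{1/25}} .
\]
Let $A'\to\infty$, then $A\to\infty$, and finally $B\to\infty$ and $\gamma\to0$. It follows that $\widehat\mu_W\in L^2(\R)$ almost surely.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rho}]
Let $W'$ and $\rho'$ be built from $U_2,U_3,\dots$ in the way that $W$ and $\rho$ are built from $U_1,U_2,\dots$. Let $f$ be the density of $\mu_{W'}$. Write $U=U_1$ and $s=(1-U)/U$. Conditioning on $\epsilon_1$ gives
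\[
D_\eta\mu_W(0)=\frac1{3U}\Big(D_{\eta/U}\mu_{W'}(0)+2D_{\eta/U}\mu_{W'}(s)\Big).
\]
The variable $s$ is independent of $W'$ and has a positive density on $(0,\infty)$. So it is almost surely a Lebesgue point of $f$. Letting $\eta\to0$ gives
\begin{equation}\label{recursion}
\rho=Y\rho'+Q\quad\text{a.s.},\qquad Y:=\frac1{3U},\qquad Q:=\frac{2f(s)}{3U}.
\end{equation}
As $f$ is an even probability density,
\[
\E Q=\frac23\,\E\int_0^\infty\frac{f(v)}{1+v}\,dv\in\Big(0,\frac13\Big].
\]

By \eqref{recursion}, $\{\rho'>0\}\subset\{\rho>0\}$ up to a null set. The two events have the same probability, so they agree almost surely. Iterating, $\{\rho>0\}$ agrees almost surely with a tail event of $(U_j)$. Its probability is at least $\P(Q>0)>0$, so it equals $1$ by Kolmogorov's zero--one law.

For the tail we use Goldie's implicit renewal theorem \cite[Lemma 2.2 and Theorem 2.3]{Go}, which states the following. Let $Y>0$ satisfy $\E Y^\kappa=1$ and $\E[Y^\kappa\log^+Y]<\infty$ for some $\kappa>0$, with $\log Y$ non-arithmetic. Then $0<\E[Y^\kappa\log Y]<\infty$. If $V\ge0$ is independent of $Y$, and
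\[
c_2:=\int_0^\infty\big(\P(V>t)-\P(YV>t)\big)t^{\kappa-1}\,dt
\]
converges absolutely, then $t^\kappa\P(V>t)\to c_2/\E[Y^\kappa\log Y]$ as $t\to\infty$.

In our case $\E Y^\kappa=3^{-\kappa}/(1-\kappa)=1$, and the other conditions on $Y$ are clear. Take $V=\rho'$, which has the law of $\rho$. By \eqref{recursion} the integrand is nonnegative, and
\[
\kappa c_2=\E\big[(Y\rho'+Q)^\kappa-(Y\rho')^\kappa\big].
\]
This is at most $\E Q^\kappa<\infty$ because $\kappa<1$. It is positive because $\P(Q>0)>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} R.~Arratia. On the central role of scale invariant Poisson processes on $(0,\infty)$. In \emph{Microsurveys in Discrete Probability}, Amer. Math. Soc., 1998. arXiv:1611.05572.

\bibitem{Bi} P.~Billingsley. On the distribution of large prime divisors. \emph{Period. Math. Hungar.}, 2:283--289, 1972.

\bibitem{BCMN} C.~Borgs, J.~Chayes, S.~Mertens, and C.~Nair. Proof of the local REM conjecture for number partitioning. I: Constant energy scales. \emph{Random Structures Algorithms}, 34:217--240, 2009.

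\bibitem{BCP} C.~Borgs, J.~Chayes, and B.~Pittel. Phase transition and finite-size scaling for the integer partitioning problem. \emph{Random Structures Algorithms}, 19:247--288, 2001.

\bibitem{CG} N.~A. Cook and H.~Gu. On the maximum of Poissonian log-correlated fields. arXiv preprint, 2026.

\bibitem{Er48} P.~Erd\H{o}s. On the density of some sequences of integers. \emph{Bull. Amer. Math. Soc.}, 54:685--692, 1948.

\bibitem{EH} P.~Erd\H{o}s and R.~R. Hall. The propinquity of divisors. \emph{Bull. London Math. Soc.}, 11:304--307, 1979.

\bibitem{ET} P.~Erd\H{o}s and G.~Tenenbaum. Sur les diviseurs cons\'ecutifs d'un entier. \emph{Bull. Soc. Math. France}, 111:125--145, 1983.

\bibitem{FGK} K.~Ford, B.~Green, and D.~Koukoulopoulos. Equal sums in random sets and the concentration of divisors. \emph{Invent. Math.}, 232:1027--1160, 2023.

\bibitem{Go} C.~M. Goldie. Implicit renewal theory and tails of solutions of random equations. \emph{Ann. Appl. Probab.}, 1:126--166, 1991.

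\bibitem{HT} R.~R. Hall and G.~Tenenbaum. \emph{Divisors}. Cambridge Tracts in Mathematics 90, Cambridge University Press, 1988.

\bibitem{HZ} J.~Hou and H.~Zhao. Equal subset sums and close divisors. arXiv:2609.26014, 2026.

\bibitem{KL} P.~Kurlberg and S.~Lester. Poisson spacing statistics for lattice points on circles. arXiv:2112.08522, 2021.

\bibitem{MT} H.~Maier and G.~Tenenbaum. On the set of divisors of an integer. \emph{Invent. Math.}, 76:121--128, 1984.

\bibitem{MS} Y.~Mao and Y.~Song. Close divisors of typical integers: the Ford--Green--Koukoulopoulos conjecture. arXiv:2609.22296, 2026.

\bibitem{RST} A.~Raouj, A.~Stef, and G.~Tenenbaum. Mesures quadratiques de la proximit\'e des diviseurs. \emph{Math. Proc. Cambridge Philos. Soc.}, 150:73--96, 2011.

\bibitem{RT} A.~Raouj and G.~Tenenbaum. Sur l'\'ecart quadratique moyen des diviseurs d'un entier normal. \emph{Math. Proc. Cambridge Philos. Soc.}, 126:399--415, 1999.

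\bibitem{Te79} G.~Tenenbaum. Lois de r\'epartition des diviseurs, 5. \emph{J. London Math. Soc. (2)}, 20:165--176, 1979.

\bibitem{Te13} G.~Tenenbaum. Some of Erd\H{o}s' unconventional problems in number theory, thirty-four years later. In \emph{Erd\H{o}s Centennial}, Bolyai Soc. Math. Stud. 25, pages 651--681, 2013. arXiv:1908.00488.

\end{thebibliography}

\end{document}
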